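\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bs}{\backslash}
\newcommand{\cusp}{\mathrm{cusp}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Res}{Res}

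\begin{document}
\title[Four-variable kernels in every rank]{Invariant four-variable automorphic kernels in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $\GL_2$ over a number field, Getz gave an invariant geometric expansion of the kernel
$$
\sum_\pi K_{\pi(f_1)}(g_{\ell1},g_{r1})K_{\pi^\vee(f_2)}(g_{\ell2},g_{r2})\Res_{s=1}L^S(s,\pi\times\pi^\vee)
$$
under restrictions on $f_1$ and $f_2$. We prove such an expansion for $\GL_n$ and its inner forms, for every $n$. We allow arbitrary test functions and determine the noncuspidal terms that then appear. The geometric side is an absolutely convergent sum over the rational points of two copies of the group. For $\GL_n$ its terms are built from explicit Hecke functions and oscillatory integrals. As an application we obtain a nonabelian trace formula for division algebras of every degree.
\end{abstract}

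\maketitle
\tableofcontents

\section{Introduction}

Let $B$ be a central simple algebra of dimension $n^2$ over a number field $F$, with reduced norm $\nu$. Put $G=B^\times$ and $H=G\times G$. The main case is $G=\GL_n$. Write $\A$ for the adeles of $F$ and $A\le G(F_\infty)$ for the group of positive real scalars, so that $A\bs G(\A)$ is identified with $G(\A)^1=\ker|\nu|$. Fix a nontrivial character $\psi$ of $F\bs\A$ and a finite set of places $S$, containing the infinite places, outside of which $B$ and $\psi$ are unramified.

Let $\cA$ be the set of discrete automorphic representations of $G(\A)^1$ that are unramified outside $S$ and have cuspidal Jacquet--Langlands transfer to $\GL_n$. For $G=\GL_n$ these are just cuspidal representations. Put $r(\pi)=\Res_{s=1}L^S(s,\pi\times\pi^\vee)$. For $f_1,f_2\in C_c^\infty(A\bs G(F_S))$ and $g_\ell,g_r\in H(\A)^1$, the four-variable kernel is
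$$
\Sigma_\cusp(g_\ell,g_r):=\sum_{\pi\in\cA}r(\pi)K_{\pi(f_1)}(g_{\ell1},g_{r1})K_{\pi^\vee(f_2)}(g_{\ell2},g_{r2}).
$$

Getz studied this kernel for $\GL_2$ in \cite{GetzKer}, with nonsolvable base change in view. In \cite[Theorem 1.1]{GetzInv} he used the circle method to expand it as a sum that is visibly invariant under $H(F)$ in both $g_\ell$ and $g_r$. That theorem assumes that both $R(f_1)$ and $R(f_2)$ have cuspidal image, and that $f_1$ and $f_2$ have a special form at one finite place. He later treated quaternion division algebras and deduced a nonabelian trace formula \cite{GetzRS}. The underlying summation formula has since been extended to arbitrary test functions \cite{GetzQuad,Hsu}.

These invariant formulae depend on the fact that $\nu(y_1)=\nu(y_2)$ is a quadric when $n=2$. The question of higher rank is raised in \cite[\S1]{GetzInv}, and as far as we know no expansion of this kind was available for any $n\ge3$. In this paper we give one for all $n$, all $B$ and all test functions.

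\subsection{Statement of the formula}
The geometric side is made from the following data.
\begin{enumerate}
\item[(i)] Let $f\in C_c^\infty(A^2\bs H(F_S))$ be arbitrary.
\item[(ii)] Let $V_1,V_2\in C_c^\infty((0,\infty))$ with $V_2(1)=1$. Define $\Phi\in C_c^\infty(H(F_S))$ by
$$
\Phi(y):=f(y)\,|\nu y_1|^{1/2}\,V_1(|\nu y_1|)\,V_2(|\nu y_2|/|\nu y_1|).
$$
\item[(iii)] For $v\notin S$ and $a\in\ZZ$ let $T_a$ be the characteristic function of the set of $g\in\gl_n(\OO_v)$ with $v(\det g)=a$. For a partition $\lambda=(\lambda_1\ge\dots\ge\lambda_n\ge0)$ let $T_\lambda=\det(T_{\lambda_i-i+j})$, computed in the spherical Hecke algebra. Put
$$
\LL_v(y):=\sum_\lambda q_v^{(1/2-n)|\lambda|}T_\lambda(y_1)T_\lambda(y_2),\qquad \LL:=\prod_{v\notin S}\LL_v,\qquad \LL^\vee(y):=\LL(y^{-1}).
$$
\item[(iv)] Let $\JJ=\prod_{v\in S}\JJ_v$, where $\JJ_v$ is the operator of \S\ref{ssec-J}. If $B$ splits at $v$, then
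\begin{equation}\label{J-formula}
\begin{split}
\JJ_v\Phi(y)=\int_{X^2}\int_N\Big(\int_{N\times\GL_n}&\Phi\big(p_1^{-1}u'xup_1y_1,\ (-1)^{n-1}p_2^{-1}xp_2y_2\big)\\
&\times\psi(x_{n1})\psi_N(uu')|\det x|^{1/2}\,du'\,dx\Big)\,du\,dp.
\end{split}
\end{equation}
Here all groups are taken over $F_v$, $N=N_n$ is the upper unitriangular group, $\psi_N(u)=\psi(\sum u_{i,i+1})$, and $X=N_{n-1}\bs\GL_{n-1}$ with $\GL_{n-1}$ in the upper left corner. The three integrals converge absolutely when performed in the order shown.
\end{enumerate}
Define a function on $H(\A)^1$ by
\begin{equation}\label{I-def}
\II_f:=\Phi\otimes\LL-\JJ\Phi\otimes\LL^\vee .
\end{equation}

For the spectral side, let $\int d\Pi$ denote integration over the Langlands decomposition of $L^2(H(F)\bs H(\A)^1)$. Thus $\Pi=\Pi_1\otimes\Pi_2$ is unitarily induced from a discrete representation of a Levi subgroup, possibly $H$ itself. Only those $\Pi$ that are unramified outside $S$ will contribute. For these we put
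$$
\cR(\Pi):=\sum_{s_0}\Res_{s=s_0}\widetilde V_1(s)L^S(s,\Pi_1\times\Pi_2),
$$
where $\widetilde V_1$ is the Mellin transform and the sum is over the finitely many poles.

\begin{thm}\label{main-thm}
For every $B$ and every $f$, the function $\II_f$ is rapidly decreasing, and
$$
\int\cR(\Pi)K_{\Pi(f)}(g_\ell,g_r)\,d\Pi=\sum_{\gamma\in H(F)}\II_f(g_\ell^{-1}\gamma g_r).
$$
Both sides converge absolutely. If $f=f_1\otimes f_2$, the terms with $\Pi_1\in\cA$ or $\Pi_2\in\cA$ add up to $\widetilde V_1(1)\Sigma_\cusp(g_\ell,g_r)$.
\end{thm}

\begin{cor}\label{cor-cusp}
Let $f=f_1\otimes f_2$, and assume one of the following:
\begin{enumerate}
\item[(a)] $G=\GL_n$ and $R(f_1)$ has cuspidal image.
\item[(b)] $B$ is a division algebra, $|S|\ge3$, and $\widetilde V_1$ vanishes to order at least $n$ at each integer $j\ne1$ with $|j|\le n$.
\end{enumerate}
Then
$$
\widetilde V_1(1)\Sigma_\cusp(g_\ell,g_r)=\sum_{\gamma\in H(F)}\II_f(g_\ell^{-1}\gamma g_r).
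$$
\end{cor}

Case (a) is the rank $n$ counterpart of \cite[Theorem 1.1]{GetzInv}. It needs no condition on $f_2$, no auxiliary place and no class number hypothesis. If one does not ask for an explicit summand, then $\Sigma_\cusp$ by itself has an invariant expansion with no hypothesis at all:

\begin{thm}\label{thm-isolate}
For every $B$, $f_1$ and $f_2$ there is a rapidly decreasing function $\II^\cusp$ on $H(\A)^1$ such that
$\Sigma_\cusp(g_\ell,g_r)=\sum_{\gamma\in H(F)}\II^\cusp(g_\ell^{-1}\gamma g_r)$.
\end{thm}

\noindent\emph{Remarks.}
\begin{enumerate}
\item For $G=\GL_n$, no representation, local or global, is needed to write down $\II_f$. At the finitely many places where $B$ does not split we have only the Plancherel definition of $\JJ_v$. The function $\II^\cusp$ is less explicit, since its construction uses cusp forms.
\item For $n=2$ and $|\det y_1|=|\det y_2|$ one has
$$
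\LL_v(y)=|\det y_1|^{3/2}\sum_{j\ge0}q_v^{2j}\mathbf{1}_{\gl_2(\OO_v)^2}(\varpi^{-j}y).
$$
Up to normalization this is the basic function of \cite{GetzRS}. It corresponds to the sum over $c$ in \cite[Theorem 1.1]{GetzInv}.
\item The noncuspidal terms in Theorem \ref{main-thm} do not vanish in general. For Borel Eisenstein series one meets $\prod_{i,j}\zeta_F^S(s+\lambda_i+\mu_j)$, which generically has $n^2$ poles.
\item The condition on $V_1$ in (b) is compatible with $\widetilde V_1(1)=1$. It is arranged by applying a polynomial in $t\,d/dt$.
\end{enumerate}

\subsection{An application}
The purpose of the formula in \cite{GetzInv} is to be integrated over two twisted diagonals. Let $\theta_1,\theta_2$ be ring automorphisms of $B$, not necessarily $F$-linear, and let $\theta=(\theta_1,\theta_2)$ act on $H(\A)^1$. Put
$$
\tr_{\theta_i}\pi(f_i):=\int_{G(F)\bs G(\A)^1}K_{\pi(f_i)}(x,\theta_i(x))\,dx.
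$$

\begin{cor}\label{cor-trace}
In case (b) of Corollary \ref{cor-cusp} one has
$$
\widetilde V_1(1)\sum_{\pi}r(\pi)\tr_{\theta_1}\pi(f_1)\tr_{\theta_2}\pi^\vee(f_2)=\sum_{\gamma}\int_{H(F)_\gamma\bs H(\A)^1}\II_f(x^{-1}\gamma\theta(x))\,dx.
$$
On the left, $\pi$ runs over the members of $\cA$ whose class is fixed by $\langle\theta_1,\theta_2\rangle$. On the right, $\gamma$ runs over the $\theta$-conjugacy classes in $H(F)$, and $H(F)_\gamma$ is the twisted centralizer. Everything converges absolutely.
\end{cor}

For instance, $B$ may come from a subfield $F_0$ with $\mathrm{Gal}(F/F_0)=\langle\theta_1,\theta_2\rangle$ simple and nonabelian. The trace formula of \cite{GetzRS} has $n=2$ and detects invariance up to a twist by a character. See also \cite{GH} for $\GL_2$.

\subsection{The method}
In place of the circle method we use the functional equation of $L(s,\Pi_1\times\Pi_2)$. It writes $\cR(\Pi)$ as a difference of two contour integrals, and these correspond to the two terms of \eqref{I-def}. Theorem \ref{main-thm} is therefore a summation formula of the type conjectured by Braverman and Kazhdan \cite{BK}. The idea of obtaining such formulae spectrally from functional equations is due to L.~Lafforgue \cite{Laf}. Unlike \cite{GetzRS}, our argument does not give a new proof of the functional equation.

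Two local problems have to be solved. The function $y\mapsto\JJ_v\Phi(y^{-1})$ is the Fourier transform attached to the tensor product. It is constructed spectrally in \cite{Laf,GGH}, and its nonarchimedean theory is developed in \cite{HY}. At an infinite place \cite{GGH} gives bounds of Harish-Chandra type, which do not suffice for summing over $H(F)$. We prove rapid decay by showing that $\JJ_v$ converts an explicit differential operator into multiplication by $y_1^{-1}$. The strategy of commuting a multiplier past polynomials in $L^2$ appears in \cite{BLZZ}, for entire functions of the infinitesimal character.

The second problem is to make $\JJ_v$ geometric. We prove \eqref{J-formula} by combining the classical Fourier inversion on the mirabolic subgroup with the local functional equation of \cite{JPSS}. We read the latter through the unfolding map of Sakellaridis and Venkatesh \cite{SV}.

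\subsection{Outline of the paper}
In \S\ref{sec-gamma} we recall what we need about $\gamma$-factors and define $\JJ$. Formula \eqref{J-formula} is proved in \S\ref{sec-osc}. The function $\LL$ is studied in \S\ref{sec-unr}, and the estimates for $\JJ\Phi$ are in \S\ref{sec-bounds}. We prove Theorem \ref{main-thm} and its corollaries in \S\ref{sec-spec}, and Theorem \ref{thm-isolate} in \S\ref{sec-isolate}.

\subsection{Notation}
For $v\notin S$ we identify $G(F_v)$ with $\GL_n(F_v)$ using a maximal order of $B$, and we give $\GL_n(\OO_v)$ volume $1$. Test functions at $S$ are extended by the unit of the Hecke algebra outside $S$. We give $A$ the measure $dt/t$, where $t=|\nu|$. In \eqref{J-formula} and \S\ref{sec-osc} we use the measures $|\det x|^{-m}\prod dx_{ij}$ on $\GL_m$ and $\prod du_{ij}$ on $N_m$, with self-dual additive measures.

For $y\in H$ put $\nu(y)=\nu(y_1)\nu(y_2)$. For a representation $\pi$ of $H$ and $z\in\CC^2$ put $\pi_z(y)=|\nu y_1|^{z_1}|\nu y_2|^{z_2}\pi(y)$. Let $|y|_v$ be a norm on $B_v^2$, the maximum norm if $v\notin S$. Put $\|y\|_v=\max(1,|y|_v,|y^{-1}|_v)$ and $\|y\|=\prod_v\|y\|_v$. A smooth function on $H(\A)^1$ or $G(\A)^1$ is \emph{rapidly decreasing} if it is bi-invariant under a compact open subgroup of the finite adelic points and all of its two-sided derivatives are $O(\|y\|^{-M})$ for every $M$.

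We write $c(\pi)$ for $1$ plus the norm of the archimedean infinitesimal character of $\pi$. Finally,
$$
K_{\Pi(\phi)}(x,y):=\sum_\varphi E(x,\Pi(\phi)\varphi)\overline{E(y,\varphi)},
$$
where $\varphi$ runs over an orthonormal basis of $\Pi$ adapted to the $K$-types. Here $E(\cdot,\varphi)$ is the Eisenstein series, or $\varphi$ itself if $\Pi$ is discrete. The measure $d\Pi$ is normalized so that Parseval's identity holds \cite[\S7]{Arthur}.

\section{The $\gamma$-factor}\label{sec-gamma}

\subsection{Local factors}
Let $k=F_v$. By the local Langlands and Jacquet--Langlands correspondences, an irreducible admissible representation $\pi$ of $G(k)$ has an $n$-dimensional parameter $\phi_\pi$. For a representation $\pi=\pi_1\otimes\pi_2$ of $H(k)$ put
$$
\gamma(s,\pi)=\gamma(s,\pi_1\times\pi_2):=\gamma(s,\phi_{\pi_1}\otimes\phi_{\pi_2},\psi).
$$
For generic representations of $\GL_n$ this is the factor of \cite{JPSS,Jacquet}. We write $\phi\sim\phi'$ if $\gamma(s,\phi\otimes\tau,\psi)=\gamma(s,\phi'\otimes\tau,\psi)$ for all parameters $\tau$.

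\begin{lem}\label{lem-gamma}
\textup{(a)} If $k$ is archimedean, every parameter is equivalent to a sum of quasi-characters with the same infinitesimal character.

\textup{(b)} If $\pi$ is an irreducible subquotient of the representation induced from $\rho_1\otimes\dots\otimes\rho_m$, then $\phi_\pi\sim\bigoplus\phi_{\rho_i}$.

\textup{(c)} For tempered $\pi$, the function $\gamma(s,\pi)$ is holomorphic for $\re s<1$ and has modulus $1$ for $\re s=\frac12$. Locally uniformly in $\re s<1$, it is $O(c(\pi)^{O(1)})$ if $k$ is archimedean, and it is bounded on the tempered part of each Bernstein component otherwise. The same holds with $\pi_2$ replaced by a unitary character of $k^\times$.
\end{lem}

\begin{proof}
For (a) we need only treat $k=\RR$ and $\phi=\mathrm{Ind}(z^a\bar z^b)$ with $a-b\in\ZZ_{>0}$. Take $\phi'=|\cdot|^a\mathrm{sgn}^{a-b+1}\oplus|\cdot|^b$. The determinants agree, so we may take $\psi$ standard. For one-dimensional $\tau$ the required identity is in \cite[\S5]{JL}. For $\tau$ induced from $\CC^\times$, inductivity in degree zero reduces us to comparing the twists of $z^a\bar z^b\oplus z^b\bar z^a$ and of $(z\bar z)^a\oplus(z\bar z)^b$ by a quasi-character of $\CC^\times$. Their factors agree, since for every quasi-character
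$$
\gamma(s,z^\alpha\bar z^\beta)=i^{\alpha-\beta}\,\Gamma_\CC(1-s-\beta)/\Gamma_\CC(s+\alpha).
$$

In the nonarchimedean case of (b), $\gamma$-factors depend only on the underlying semisimple representation of the Weil group. For $\phi_\pi$ this is determined by the cuspidal support (for inner forms see \cite{DKV}). In the archimedean case, (a) allows us to assume that $\tau$ is a quasi-character. Write $B_v=M_m(D)$ with $D$ a division algebra. Then $\gamma(s,\phi_\pi\otimes\tau,\psi)$ is $(-1)^{n-m}$ times the Godement--Jacquet factor, which is multiplicative for subquotients of induced representations \cite{GJ}.

For (c), write $\gamma(s,\pi)=\varepsilon(s,\pi)L(1-s,\pi^\vee)/L(s,\pi)$. At a finite place $L(s,\pi)$ is a product of at most $n^2$ factors $(1-\alpha q^{-s})^{-1}$ with $|\alpha|\le1$, and the conductor is bounded on a Bernstein component. At an infinite place, apply Stirling's formula to the ratios $\Gamma_\RR(1-s+\bar\mu)/\Gamma_\RR(s+\mu)$, in which $\re\mu\ge0$ and $|\mu|\ll c(\pi)$.
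\end{proof}

\subsection{The operator $\JJ$}\label{ssec-J}
By Lemma \ref{lem-gamma}(c) and the Plancherel theorem, there is a unique unitary operator $\JJ_v$ on $L^2(H(k))$ such that
\begin{equation}\label{J-def}
\pi(\JJ_v\Phi)=\gamma(\tfrac12,\pi)\pi(\Phi)\quad\text{for almost all tempered }\pi.
\end{equation}
Let $\JJ$ be the tensor product of these operators over $v\in S$, and let $\gamma_S(s,\pi)$ be the corresponding product of factors. When working locally we drop the subscript $v$.

The operator $\JJ$ commutes with left and right translations. By \cite{DM}, every $\Phi\in C_c^\infty$ is a finite sum of convolutions $\Phi'*\Phi''$ of such functions, and $\JJ(\Phi'*\Phi'')=(\JJ\Phi')*\Phi''$. Hence
\begin{equation}\label{J-bounded}
\JJ\Phi\text{ is smooth and bounded for }\Phi\in C_c^\infty .
\end{equation}

\subsection{Global $L$-functions}\label{ssec-global}
Let $\tau,\tau'$ be unitary cuspidal representations of general linear groups, trivial on $A$ and unramified outside $S$. We use the following facts \cite{JPSS,Jacquet,MW,GS}. The function $L^S(s,\tau\times\tau')$ has polynomial growth in vertical strips and equals $\gamma_S(s,\tau\times\tau')L^S(1-s,\tau^\vee\times\tau'^\vee)$. The completed $L$-function is entire unless $\tau'\cong\tau^\vee$, in which case it has simple poles at $0$ and $1$ and no others.

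Each local factor $L(s,\tau_v\times\tau_v^\vee)$ has a pole at $0$, because $\phi\otimes\phi^\vee$ has a trivial summand. So $s=1$ is the only pole of $L^S(s,\tau\times\tau^\vee)$, and
\begin{equation}\label{zero}
\mathrm{ord}_{s=0}L^S(s,\tau\times\tau^\vee)\ge|S|-1.
\end{equation}

By \cite{Bad,BR}, the discrete spectrum of $G$ has multiplicity one, and there is an injection $\pi\mapsto\pi^*$ into the discrete spectrum of $\GL_n$ with $\mathrm{LJ}(\pi_v^*)=\pm\pi_v$ for all $v$. If $\pi^*$ is cuspidal then so is $\pi$. Here $\mathrm{LJ}$ is a map of Grothendieck groups. It sends a standard module either to zero or, up to sign, to the standard module with the same parameter. By Lemma \ref{lem-gamma}(b), standard modules are homogeneous for the grading by $\sim$-classes. Thus $\mathrm{LJ}$ preserves this grading, and $\phi_{\pi_v}\sim\phi_{\pi_v^*}$. By \cite{MW}, $\pi^*$ is the Speh representation $\mathrm{Sp}(\tau,m)$ for some cuspidal $\tau$ on $\GL_{n/m}$. This is a constituent of the representation induced from $\tau|\cdot|^{(m-1)/2}\otimes\dots\otimes\tau|\cdot|^{(1-m)/2}$.

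Apply this to the factors of a Levi subgroup and use Lemma \ref{lem-gamma}(b) again. We obtain lists $(\tau_i,s_i)$ and $(\tau'_j,s'_j)$ attached to $\Pi_1$ and $\Pi_2$, each of total degree $n$, such that
\begin{equation}\label{factor}
L^S(s,\Pi):=L^S(s,\Pi_1\times\Pi_2)=\prod_{i,j}L^S(s+s_i+s'_j,\tau_i\times\tau'_j).
\end{equation}
The factor $\gamma_S(s,\Pi)$ is the same for all irreducible summands of $\Pi_S$ and has the same factorization. Hence $L^S(s,\Pi)$ has finitely many poles, grows polynomially in vertical strips, and satisfies
\begin{equation}\label{FE}
L^S(s,\Pi)=\gamma_S(s,\Pi)L^S(1-s,\Pi^\vee).
\end{equation}

\section{The transform as an oscillatory integral}\label{sec-osc}

In this section $k=F_v$, $G=\GL_n(k)$ and $H=G\times G$. Our goal is the following proposition:

\begin{prop}\label{prop-osc}
Formula \eqref{J-formula} holds for all $\Phi\in C_c^\infty(H)$.
\end{prop}

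Let $e$ be the last standard row vector and $e'$ the first standard column vector. Let $P$ be the stabilizer of $e$, so that $X=N\bs P$. For a row vector $w\ne0$ choose $x_w\in G$ with $ex_w=w$. Separating the last row of $x$ gives
\begin{equation}\label{meas}
\int_{N\bs G}\eta(x)|\det x|\,dx=\int_{k^n}\int_X\eta(px_w)\,dp\,dw.
\end{equation}
We write $\cS$ for Schwartz spaces, which means $C_c^\infty$ if $k$ is nonarchimedean. Let $\varphi\in\cS(G)$, let $a,a'$ be diagonal, and let $\kappa,\kappa'$ lie in the maximal compact subgroup. Substituting $u\mapsto aua^{-1}$ and integrating by parts, we find for every $M$ that
\begin{equation}\label{gauge}
\int_N\varphi\big((a\kappa)^{-1}uaa'\kappa'\big)\psi_N(u)\,du\ll\delta(a)\|a'\|^{-M}\prod_{i<n}(1+|a_i/a_{i+1}|)^{-M}.
\end{equation}
Here $\delta$ is the modulus character of the Borel subgroup, and the implied constant is a continuous seminorm of $\varphi$.

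\begin{lem}\label{lem-inv}
For $\varphi\in C_c^\infty(P)$ one has
$$
\int_X\Big(\int_N\varphi(p^{-1}up)\psi_N(u)\,du\Big)dp=\varphi(1),
$$
and the outer integral converges absolutely.
\end{lem}

\begin{proof}
By \eqref{gauge}, the outer integral is dominated by that of $|\det a|\prod_{i<n}(1+|a_i/a_{i+1}|)^{-M}$ over diagonal $a$ with $a_n=1$, which is finite. We induct on $n$, the case $n=1$ being trivial. For $g\in\GL_{n-1}$ put
$$
\varphi_w(g)=\int_{k^{n-1}}\varphi\begin{pmatrix}g&b\\0&1\end{pmatrix}\psi(wb)\,db.
$$
The inner integral is $|\det p|\int_{N_{n-1}}\varphi_w(p^{-1}up)\psi_N(u)\,du$, where $w$ is the last row of $p\in\GL_{n-1}$. Apply \eqref{meas} for $\GL_{n-1}$, and then the inductive hypothesis for $\varphi_w(x_w^{-1}\,\cdot\,x_w)$. The result is $\int\varphi_w(1)\,dw=\varphi(1)$.
\end{proof}

Put $\vartheta(u_1,u_2)=\psi_N(u_1)\psi_N(u_2)^{-1}$. Let $\cW$ be the $L^2$-space of functions on $H$ with $\xi(uh)=\vartheta(u)^{-1}\xi(h)$ for $u\in N^2$. Let $\cW_c$ be the subspace of smooth functions with compact support modulo $N^2$. For $\Psi\in\cS(G\times k^n)$ put $\widehat\Psi(g,b)=\int\Psi(g,w)\psi(wb)\,dw$. For such $\Psi$ and for $\xi\in\cW_c$ define
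\begin{align*}
U\Psi(g_1,g_2)&=|\det g_2|^{1/2}\int_N\Psi(g_2^{-1}ug_1,eg_2)\psi_N(u)\,du,\\
U'\widehat\Psi(g_1,g_2)&=|\det g_2|^{-1/2}\int_N\widehat\Psi(g_2^{-1}ug_1,g_2^{-1}e')\psi_N(u)\,du,\\
Q\xi(g,w)&=\int_X\xi(px_wg,px_w)|\det px_w|^{-1/2}\,dp.
\end{align*}
By \eqref{meas},
\begin{equation}\label{Qhat}
\widehat{Q\xi}(g,b)=\int_{N\bs G}\xi(xg,x)\psi(exb)|\det x|^{1/2}\,dx.
\end{equation}

\begin{lem}\label{lem-Q}
The map $Q$ is continuous from $\cW_c$ to $\cS(G\times k^n)$, and $UQ\xi=\xi$.
\end{lem}

\begin{proof}
We write $Q=Q_n$ and induct on $n$, the case $n=1$ being clear. The function $Q_n\xi(g,w)$ vanishes unless $w$ and $w'=wg$ lie in a fixed compact subset of $k^n-\{0\}$. Locally we may choose $x_w$ smoothly in $w$. Write
$x_wg=\left(\begin{smallmatrix}m&b\\0&1\end{smallmatrix}\right)x_{w'}$, and use $(w,w',m,b)$ as coordinates. On $\GL_{n-1}^2$ put
$$
\xi'(g_1,g_2)=\xi(g_1x_{w'},g_2x_w)|\det g_2|^{-1}|\det x_w|^{-1/2}.
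$$
This lies in the space $\cW_c$ for $\GL_{n-1}$ and depends smoothly on $(w,w')$. By \eqref{Qhat} for $\GL_{n-1}$,
$$
Q_n\xi(g,w)=\widehat{Q_{n-1}\xi'}(m,-b).
$$
By induction this is Schwartz in $(m,b)$, as are its derivatives in $(w,w')$, with continuous dependence on $\xi$. This proves the first claim.

Now take $w=w'=e$ and $x_e=1$. Fourier inversion in $b$ gives
$$
UQ_n\xi(1,1)=UQ_{n-1}\xi'(1,1)=\xi(1,1).
$$
The definitions show that $UQ$ commutes with right translations, so the second claim follows.
\end{proof}

We use the Whittaker--Plancherel theorem in the following form (see \cite[\S2]{BP}). For tempered $\pi$, a function $\xi\in\cW_c$ defines the functional $W\mapsto\int_{N^2\bs H}\xi W$ on the $\vartheta$-Whittaker model of $\pi$. This assignment extends to a unitary isomorphism of $\cW$ with a direct integral of the representations $\pi^\vee$. Let $\JJ$ act on $\cW$ by $\gamma(\frac12,\pi)$ on $\pi^\vee$.

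Suppose that $\xi\in\cW$ is smooth and integrable against every tempered $W$. Then its components are still given by these integrals for almost all $\pi$. Indeed, multiply $\xi$ by an increasing sequence of cutoff functions, pass to a subsequence whose transforms converge almost everywhere, and use dominated convergence.

\begin{lem}\label{lem-Whit}
For $\xi\in\cW_c$ one has
$$
\JJ\xi(g_1,(-1)^{n-1}g_2)=\int_N\Big(\int_{N\bs G}\xi(xug_1,xg_2)\psi(x_{n1})|\det x|^{1/2}dx\Big)\psi_N(u)\,du,
$$
and the outer integral converges absolutely.
\end{lem}

\begin{proof}
Put $a_0=a_{n+1}=1$. By \eqref{gauge},
$$
U\Psi(aa'\kappa',a\kappa)\ll\delta(a)\|a'\|^{-M}|\det a|^{1/2}\prod_{i=1}^n(1+|a_i/a_{i+1}|)^{-M}.
$$
The function $U'\widehat\Psi$ satisfies the same bound with $|\det a|^{-1/2}$ and with $0\le i\le n-1$. A tempered Whittaker function on $G$ is $O(\delta(a)^{1/2}(1+\log\|a\|)^{O(1)})$ at $a\kappa$. It follows that $U$ and $U'$ are continuous maps into $\cW$, and that their values are integrable against tempered Whittaker functions.

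Let $\Psi=\varphi\otimes\eta$, let $W=W_1\otimes W_2$, and put $W_1'=\pi_1(\varphi)W_1$. Unfolding the integral over $g_1$ gives
\begin{align*}
\int U\Psi\cdot W&=\int_{N\bs G}W_1'(g)W_2(g)\eta(eg)|\det g|^{1/2}\,dg,\\
\int U'\widehat\Psi\cdot W&=\int_{N\bs G}W_1'(g)W_2(g)\widehat\eta(g^{-1}e')|\det g|^{-1/2}\,dg.
\end{align*}
In the second integral substitute $g\mapsto w_0\,{}^tg^{-1}$, where $w_0$ is the antidiagonal permutation matrix. The two integrals are then the two sides of the local functional equation at $s=\frac12$ \cite[Theorem 2.7]{JPSS}, \cite{Jacquet}. That equation says that the second is $\omega_{\pi_2}(-1)^{n-1}\gamma(\frac12,\pi)$ times the first. Therefore
$$
(\JJ U\Psi)(g_1,(-1)^{n-1}g_2)=U'\widehat\Psi(g_1,g_2).
$$
By continuity this holds for all $\Psi$. Take $\Psi=Q\xi$, use Lemma \ref{lem-Q} and \eqref{Qhat}, and substitute $x\mapsto xg_2$. The integral over $N$ converges because $\widehat{Q\xi}$ is Schwartz.
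\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-osc}]
For $p\in P^2$ define $\xi_{\Phi,p}\in\cW_c$ by
$$
\xi_{\Phi,p}(h)=\int_{N^2}\Phi(p^{-1}uh)\vartheta(u)\,du.
$$
Suppose that $\Phi(g)=\int_H\Phi'(gh)\overline{\Phi''(h)}\,dh$ with $\Phi',\Phi''\in C_c^\infty(H)$. Unfolding gives
$$
\langle\xi_{\Phi',p},\xi_{\Phi'',p}\rangle=\xi_{\Phi,p}(p),\qquad\langle\JJ\xi_{\Phi',p},\xi_{\Phi'',p}\rangle=(\JJ\xi_{\Phi,p})(p).
$$
Apply Lemma \ref{lem-inv} in each variable to the first identity. It shows that $\Phi'\mapsto(\xi_{\Phi',p})_p$ extends to an isometry of $L^2(H)$ into $\int^\oplus_{X^2}\cW\,dp$. This isometry commutes with right translations. It therefore respects the spectral decompositions, and so it commutes with $\JJ$. The second identity now gives
$$
\JJ\Phi(1)=\langle\JJ\Phi',\Phi''\rangle=\int_{X^2}(\JJ\xi_{\Phi,p})(p)\,dp,
$$
with absolute convergence by Cauchy--Schwarz. By \cite{DM} the outer terms agree for all $\Phi\in C_c^\infty(H)$. Translating, we obtain $\JJ\Phi(y)=\int_{X^2}(\JJ\xi_{\Phi,p})(py)\,dp$.

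Insert Lemma \ref{lem-Whit} and the definition of $\xi_{\Phi,p}$. Combine the integrals over $u_2\in N$ and $x\in N\bs G$ into one over $G$, and put $u'=u_1u_2^{-1}$. This yields \eqref{J-formula}.
\end{proof}

\section{Unramified computations}\label{sec-unr}

\begin{lem}\label{lem-basic}
For every $M$ and all sufficiently large $\sigma$ one has $|\nu(y)|^\sigma|\LL(y)|\le\|y\|^{-M}$ on $H(\A^S)$. Let $\Pi$ be unitary and unramified outside $S$. For $\re z_1=\re z_2$ large, $\Pi_z^S(\LL)$ is $L^S(\frac12+z_1+z_2,\Pi)$ times the projection onto the spherical vector.
\end{lem}

\begin{proof}
Fix $v\notin S$. The terms of $\LL_v$ with $|\lambda|=m$ are supported on pairs of integral matrices whose determinants both have valuation $m$. There $|\nu(y)|=q^{-2m}$ and $\|y\|\le q^m$. The term $m=0$ is the unit of the Hecke algebra. Counting lattices gives $\|T_a\|_1\le q^{2na}$. Hence $|T_\lambda|\le\|T_\lambda\|_1\le n!\,q^{2nm}$. There are at most $2^m$ partitions of $m$. So $|\LL_v(y)|\le q^{Cm}$ with $C$ depending only on $n$, which proves the bound.

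Let $\alpha,\beta$ be the Satake parameters of $\Pi_{1v},\Pi_{2v}$. By the unramified computation of \cite{GJ}, $T_a$ has eigenvalue $q^{a(n-1)/2}h_a(\alpha)$, where $h_a$ is the complete symmetric polynomial. By the Jacobi--Trudi identity, $T_\lambda$ has eigenvalue $q^{|\lambda|(n-1)/2}s_\lambda(\alpha)$, where $s_\lambda$ is the Schur polynomial. With $s=\frac12+z_1+z_2$, Cauchy's identity shows that the eigenvalue of $\LL_v$ is
$$
\sum_\lambda s_\lambda(\alpha)s_\lambda(\beta)q^{-s|\lambda|}=\prod_{i,j}(1-\alpha_i\beta_jq^{-s})^{-1}.\qedhere
$$
\end{proof}

\section{Bounds for the local transform}\label{sec-bounds}

\subsection{Archimedean places}

\begin{prop}\label{prop-arch}
For $\Phi\in C_c^\infty(H(F_\infty))$ and every $M$,
$$
\JJ\Phi(y)\ll\prod_{v\mid\infty}(1+|y^{-1}|_v)^{-M}.
$$
\end{prop}

The proposition rests on a commutation relation. Fix $v\mid\infty$ and write $k=F_v$, $G=G(k)$ and $H=H(k)$. Choose a continuous embedding $k\to\CC$ and an isomorphism $B_v\otimes_k\CC\cong\gl_n(\CC)$. Elements of $G$ then become complex matrices. Moreover $\gl_n(\CC)$ is a direct factor of the complexified Lie algebra of $G$, so each $Z\in\gl_n(\CC)$ defines a left invariant vector field $R_Z$.

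We define two operators on $\CC^n$-valued functions on $G$. Let $Y$ be multiplication by the matrix $g^{-1}$. Let $\mathsf E$ be the matrix of vector fields $\mathsf E_{ij}=R_{e_{ji}}$, where the $e_{ji}$ are the matrix units. On $H$ we let both act in the first variable.

\begin{lem}\label{lem-comm}
There is a matrix $D$ of differential operators on $H$ such that $Y\JJ\Phi=\JJ D\Phi$ for all $\Phi\in C_c^\infty(H)^n$.
\end{lem}

\begin{proof}
We first treat twists by a character. Let $\chi$ be a unitary character of $k^\times$, and let $\JJ_\chi$ be the unitary operator on $L^2(G)$ with multiplier $\gamma(\frac12,\pi\times\chi)$. For $\varphi\in C_c^\infty(G)$ and a suitable Haar measure,
\begin{equation}\label{GJ}
\JJ_\chi\varphi(g)=\pm\int_G\varphi(x)\,\psi(\tr xg^{-1})\,(\chi^{-1}|\cdot|^{n/2})(\nu(xg^{-1}))\,dx.
\end{equation}
This is the Godement--Jacquet functional equation at $s=\frac12$ \cite{GJ}. Indeed, the right side is in $L^2(G)$ by the Plancherel theorem on $B_v$. It is integrable against tempered matrix coefficients, so the cutoff argument preceding Lemma \ref{lem-Whit} computes its transform.

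For any quasi-character $\chi$, let $a(\chi)$ be the number such that $R_Z$ multiplies the function $(\chi^{-1}|\cdot|^{n/2})\circ\nu$ by $a(\chi)\tr Z$. Thus $n/2-a(\chi)$ is the exponent of $\chi$ at the chosen embedding. In the variable $x$, the operator $R_Z$ multiplies $\psi(\tr xg^{-1})$ by $c_\psi\tr(Zg^{-1}x)$, for a constant $c_\psi\ne0$. Integration by parts in \eqref{GJ} therefore gives $\JJ_\chi(\mathsf E+a(\chi))=-c_\psi Y\JJ_\chi Y^{-1}$. Equivalently,
\begin{equation}\label{comm1}
Y\JJ_\chi=-c_\psi^{-1}\JJ_\chi(\mathsf E+a(\chi))Y\quad\text{on }C_c^\infty(G)^n.
\end{equation}

Next we iterate this relation. Let $\mathcal E$ be the Fr\'echet space of smooth $\varphi$ such that $\mathsf p(g^{-1})R_u\varphi\in L^2(G)$ for all polynomials $\mathsf p$ on the real vector space $B_v$ and all $u$ in the enveloping algebra. It is stable under the entries of $Y$ and $\mathsf E$. Using cutoffs with uniformly bounded derivatives, one sees that $C_c^\infty(G)$ is dense in it. The operator $\JJ_\chi$ is unitary and commutes with each $R_u$. Together with \eqref{comm1} for all embeddings of $k$, this bounds each seminorm of $\JJ_\chi\varphi$ by seminorms of $\varphi$. So $\JJ_\chi$ preserves $\mathcal E$, and \eqref{comm1} holds on $\mathcal E^n$. For unitary $\chi_1,\dots,\chi_n$ we conclude that
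$$
Y\JJ_{\chi_1}\cdots\JJ_{\chi_n}=\JJ_{\chi_1}\cdots\JJ_{\chi_n}D_\chi,\qquad D_\chi:=(-c_\psi)^{-n}\prod_{j=1}^n(\mathsf E+a(\chi_j))\circ Y.
$$
For $\varphi,\varphi'\in C_c^\infty(G)^n$ put $[\varphi,\varphi']_\pi=\sum_i\tr(\pi(\varphi_i)\pi(\varphi_i')^*)$. By the Plancherel formula the last identity gives
\begin{equation}\label{weak}
\int\prod_j\gamma(\tfrac12,\pi_1\times\chi_j)\Big([\varphi,Y^*\varphi']_{\pi_1}-[D_\chi\varphi,\varphi']_{\pi_1}\Big)\,d\pi_1=0.
\end{equation}

We now continue \eqref{weak} analytically, twice. The brackets are integrable against any power of $c(\pi_1)$, because the center of the enveloping algebra preserves $C_c^\infty(G)$. By Lemma \ref{lem-gamma}(c), the left side is holomorphic in quasi-characters with $|\chi_j|=|\cdot|^{\sigma_j}$ and $\sigma_j<\frac12$. Hence \eqref{weak} holds in that region.

Let $\pi_2$ be tempered, and choose $\chi_1\oplus\dots\oplus\chi_n\sim\phi_{\pi_2}$ as in Lemma \ref{lem-gamma}(a). These $\chi_j$ need not be unitary, but \eqref{weak} applies to the $\chi_j|\cdot|^s$ when $\re s$ is sufficiently negative. The product of $\gamma$-factors is then $\gamma(\frac12+s,\pi_1\times\pi_2)$. By Lemma \ref{lem-gamma}(c) the integral is holomorphic for $\re s<\frac12$, so we may put $s=0$:
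\begin{equation}\label{weak2}
\int\gamma(\tfrac12,\pi_1\times\pi_2)\Big([\varphi,Y^*\varphi']_{\pi_1}-[D_\chi\varphi,\varphi']_{\pi_1}\Big)\,d\pi_1=0.
\end{equation}

The $i$th elementary symmetric function of the $a(\chi_j)$ is a polynomial in the infinitesimal character of $\pi_2$. By the Harish-Chandra isomorphism there is a bi-invariant differential operator $Z_i$, independent of $\pi_2$, such that $\pi_2(Z_i\eta)$ is this number times $\pi_2(\eta)$. Let $Z_i$ act in the second variable, and put
$$
D:=(-c_\psi)^{-n}\sum_{i=0}^nZ_i\,\mathsf E^{n-i}\circ Y.
$$
Multiply \eqref{weak2} by $\tr(\pi_2(\eta)\pi_2(\eta')^*)$, where $\eta,\eta'\in C_c^\infty(G)$, and integrate over $\pi_2$. We obtain $\langle\JJ\Phi,Y^*\Phi'\rangle=\langle\JJ D\Phi,\Phi'\rangle$ for $\Phi=\varphi\otimes\eta$ and $\Phi'=\varphi'\otimes\eta'$. Such tensors span a dense subspace of $C_c^\infty(H)^n$, and the lemma follows.
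\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-arch}]
By density of tensors, Lemma \ref{lem-comm} remains true on $H(F_\infty)$. By symmetry it also holds for the second variable. As the place and the embedding vary, the matrix entries span the complex-valued $\RR$-linear forms on $B_\infty$. So for every polynomial $\mathsf p$ on $B_\infty^2$, repeated use of the lemma gives $\mathsf p(y^{-1})\JJ\Phi(y)=\JJ\Phi'(y)$ for some $\Phi'\in C_c^\infty(H(F_\infty))$. This is bounded by \eqref{J-bounded}.
\end{proof}

\subsection{Nonarchimedean places}
A crude bound on the support is enough for us. Finer results can be found in \cite{HY}.

\begin{prop}\label{prop-na}
Let $v$ be finite and $\Phi\in C_c^\infty(H(F_v))$. There is a $C>0$ such that $\|y\|\ll|\nu(y)|^C$ on the support of $\JJ\Phi$.
\end{prop}

\begin{proof}
We may assume that $|\nu|$ is constant on the support of $\Phi$. Let $\Phi$ be bi-invariant under a compact open subgroup $K'$, with idempotent $e_{K'}$. Let $\mathfrak Z$ be the ring of regular functions on the finitely many Bernstein components with $K'$-fixed vectors. It acts on the Hecke algebra by $\pi(\zeta\Phi)=\zeta(\pi)\pi(\Phi)$ \cite{Bern}.

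Put $t=q^s$. By Lemma \ref{lem-gamma}(b), $\gamma(\frac12+s,\pi)=a(t)/b(t)$, where
$$
a=\prod\varepsilon(\tfrac12+s,\rho\times\rho')L(\tfrac12+s,\rho\times\rho')^{-1},\qquad b=\prod L(\tfrac12-s,\rho^\vee\times\rho'^\vee)^{-1}.
$$
The products are over the cuspidal supports of $\pi_1$ and $\pi_2$. Thus $a\in\mathfrak Z[t^{\pm1}]$ and $b\in1+t\mathfrak Z[t]$. Expand $a/b=\sum_{j\ge j_0}\zeta_jt^j$ with $\zeta_j\in\mathfrak Z$. The recurrence $\zeta_j=a_j-\sum_{i\ge1}b_i\zeta_{j-i}$ involves only finitely many compactly supported functions $a_je_{K'}$ and $b_ie_{K'}$. Hence $\|y\|\le C_1^{j-j_0+1}$ on the support of $\zeta_j\Phi$, for some $C_1$.

Since $\zeta_j(\pi_z)=q^{j(z_1+z_2)}\zeta_j(\pi)$, the function $\zeta_je_{K'}$ is supported where $|\nu(y)|=q^{2j}$. In particular the $\zeta_j\Phi$ have disjoint supports. For tempered $\pi$, Lemma \ref{lem-gamma}(c) shows that $\sum\zeta_j(\pi)t^j$ converges on $|t|=1$ to a function of modulus $1$. So $\sum|\zeta_j(\pi)|^2=1$. It follows that $\sum\zeta_j\Phi$ converges in $L^2$, and its sum is $\JJ\Phi$. The two statements about supports now give the proposition.
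\end{proof}

\begin{cor}\label{cor-decay}
Let $\Phi\in C_c^\infty(H(F_S))$, and put $\Psi_+=\Phi\otimes\LL$ and $\Psi_-=\JJ\Phi\otimes\LL^\vee$. For every $M$ and all sufficiently large $\sigma$,
$$
|\nu(y)|^{\pm\sigma}\Psi_\pm(y)\ll\|y\|^{-M}\quad\text{on }H(\A).
$$
The restrictions of $\Psi_\pm$ to $H(\A)^1$ are rapidly decreasing.
\end{cor}

\begin{proof}
We may assume that $\Phi$ is a product of a function on $H(F_\infty)$ and functions at the finite places of $S$. Outside $S$ use Lemma \ref{lem-basic}. At the finite places of $S$ use \eqref{J-bounded} and Proposition \ref{prop-na}. At the infinite places use Proposition \ref{prop-arch} and Cramer's rule, which gives $|\nu(y)|^{-1}\|y\|\ll(1+|y^{-1}|)^{O(1)}$. Derivatives of $\Psi_\pm$ are functions of the same form, so the last claim follows.
\end{proof}

\subsection{Nontempered representations}
Local components of $\Pi$ need not be tempered, so we must extend \eqref{J-def}.

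\begin{prop}\label{prop-nontemp}
Let $\Phi\in C_c^\infty(H(F_S))$ and let $\pi$ be an irreducible unitary representation of $H(F_S)$. If $\re z_1=\re z_2=-\sigma$ with $\sigma$ sufficiently large, then
$$
\pi_z(\JJ\Phi)=\gamma_S(\tfrac12+z_1+z_2,\pi)\,\pi_z(\Phi).
$$
\end{prop}

\begin{proof}
For $\Phi'\in C_c^\infty$ and imaginary $s$, \eqref{J-def} gives
$$
\langle|\nu|^s\JJ\Phi,\Phi'\rangle=\int\gamma_S(\tfrac12+2s,\tau)\tr\big(\tau(|\nu|^s\Phi)\tau(\Phi')^*\big)\,d\tau,
$$
where $d\tau$ is the Plancherel measure. Both sides are holomorphic for $\re s<\frac14$, by Lemma \ref{lem-gamma}(c). So the identity holds at $s=-\sigma$. For large $\sigma$ the function $|\nu|^{-\sigma}\JJ\Phi$ lies in $L^1\cap L^2$ by Corollary \ref{cor-decay}. Hence, for almost all tempered $\tau$,
\begin{equation}\label{shifted}
\tau(|\nu|^{-\sigma}\JJ\Phi)=\gamma_S(\tfrac12-2\sigma,\tau)\,\tau(|\nu|^{-\sigma}\Phi).
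\end{equation}

Realize $\pi$ as a subquotient of an induced representation $I(\rho_{\lambda_0})$. Here $\rho$ is unitary, supercuspidal at the finite places, and a representation of the minimal Levi subgroup at the infinite places. The subscript denotes an unramified twist. Let $\Omega$ be an open ball containing $0$ and $\re\lambda_0$. For $\re\lambda\in\Omega$, the $K$-finite matrix coefficients of $I(\rho_\lambda)$ are holomorphic in $\lambda$ and $O(\|y\|^{O(1)})$.

Take $\tau=I(\rho_\lambda)$ in \eqref{shifted}, with $\gamma_S$ defined by the inducing data. If $\sigma$ is large, the matrix entries of both sides are holomorphic on the tube $\re\lambda\in\Omega$. This follows from Corollary \ref{cor-decay} and Lemma \ref{lem-gamma}(b),(c). They agree for almost all imaginary $\lambda$, since the Plancherel density on this family is positive almost everywhere. So they agree on the tube. Now pass to the subquotient $\pi$ and its unitary twists, using Lemma \ref{lem-gamma}(b).
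\end{proof}

\section{The spectral expansion}\label{sec-spec}

We return to the function $\Phi$ of (ii). By Corollary \ref{cor-decay}, $\II_f$ is rapidly decreasing.

\begin{prop}\label{prop-mult}
For every $\Pi$ unramified outside $S$ one has $\Pi(\II_f)=\cR(\Pi)\Pi(f)$. For all other $\Pi$ one has $\Pi(\II_f)=\Pi(f)=0$.
\end{prop}

\begin{proof}
The second statement is clear. Put $s=\frac12+z_1+z_2$. Integrating over $A^2$ gives $\Pi_z(\Phi)=\widetilde V_1(s)\widetilde V_2(z_2)\Pi(f)$. Let $\sigma$ be large. By Lemma \ref{lem-basic} and Proposition \ref{prop-nontemp},
\begin{align*}
\Pi_z(\Psi_+)&=\widetilde V_1(s)\widetilde V_2(z_2)L^S(s,\Pi)\Pi(f)&&(\re z_i=\sigma),\\
\Pi_z(\Psi_-)&=\widetilde V_1(s)\widetilde V_2(z_2)\gamma_S(s,\Pi)L^S(1-s,\Pi^\vee)\Pi(f)&&(\re z_i=-\sigma).
\end{align*}
The left sides are integrals over $H(\A)$, absolutely convergent by Corollary \ref{cor-decay}. They are the Mellin transforms of the continuous functions $a\mapsto\int_{H(\A)^1}\Psi_\pm(ah)\Pi(h)\,dh$ on $A^2$. The right sides are integrable in $z$, so we may apply Mellin inversion at $a=1$. The integral over $z_2$ contributes $V_2(1)=1$. Using \eqref{FE}, we obtain
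$$
\Pi(\II_f)=\frac1{2\pi i}\Big(\int_{\re s=\frac12+2\sigma}-\int_{\re s=\frac12-2\sigma}\Big)\widetilde V_1(s)L^S(s,\Pi)\,ds\cdot\Pi(f).
$$
The integrand decays rapidly in vertical strips, and all its poles lie between the two lines. The residue theorem finishes the proof.
\end{proof}

The next lemma is standard for compactly supported functions. We include a proof for the class we need.

\begin{lem}\label{lem-kernel}
If $\phi$ is rapidly decreasing, then
$$
\sum_{\gamma\in H(F)}\phi(x^{-1}\gamma y)=\int K_{\Pi(\phi)}(x,y)\,d\Pi.
$$
Both sides, with absolute values inserted, are locally bounded in $(x,y)$.
\end{lem}

\begin{proof}
Call the left side $K_\phi(x,y)$. Comparison with $\int\|h\|^{-M}dh$ shows that it converges absolutely. It also shows that $K_\phi$ and its derivatives are bounded in $y$, locally uniformly in $x$.

Let $\phi$ be bi-invariant under the compact open subgroup $K'$. We work in the $K'$-fixed part of $L^2(H(F)\bs H(\A)^1)$. Let $\Delta=1-\sum X_i^2$, where the $X_i$ form a basis of the Lie algebra, orthonormal for a $K_\infty$-invariant inner product. For large $m$, Sobolev's inequality shows that $u_x=\Delta^{-m}\delta_x$ is in $L^2$, with locally bounded norm. Approximating $\delta_x$ by compactly supported functions, we see that the spectral components of $u_x$ satisfy $\langle\Delta^m\varphi,u_{x,\Pi}\rangle=E(x,\varphi)$ for almost all $\Pi$.

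Put $\phi'=\Delta^m*\phi*\Delta^m$. By Parseval's identity,
$$
K_\phi(x,y)=\langle R(\phi')u_y,u_x\rangle=\int\langle\Pi(\phi')u_{y,\Pi},u_{x,\Pi}\rangle\,d\Pi.
$$
Expanding in an eigenbasis of $\Delta$ shows that the integrand is $K_{\Pi(\phi)}(x,y)$. The integral of its absolute value is at most $\|\phi'\|_1\|u_x\|\|u_y\|$.
\end{proof}

\begin{lem}\label{lem-R}
\textup{(a)} Suppose that $\Pi_1\in\cA$, or that $\Pi_2\in\cA$, or that $\Pi$ is discrete. Then $\cR(\Pi)=0$ unless $\Pi$ is discrete and $\Pi_2\cong\Pi_1^\vee$.

\textup{(b)} If $\pi\in\cA$, then $\cR(\pi\otimes\pi^\vee)=\widetilde V_1(1)r(\pi)$.

\textup{(c)} Let $S$ and $V_1$ be as in Corollary \ref{cor-cusp}(b). Then $\cR(\pi\otimes\pi^\vee)=0$ for discrete $\pi\notin\cA$.
\end{lem}

\begin{proof}
A pole of \eqref{factor} requires $\tau_j'\cong\tau_i^\vee$ for some $i,j$. If one of the two lists consists of a single representation of degree $n$, then so must the other, and $\Pi$ is discrete. If $\Pi$ is discrete, write $\Pi_1^*=\mathrm{Sp}(\tau,m)$ and $\Pi_2^*=\mathrm{Sp}(\tau',m')$. Then $\tau'\cong\tau^\vee$, and comparing degrees gives $m'=m$. Injectivity of the transfer proves (a). Part (b) is immediate from \S\ref{ssec-global}.

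In (c) we have $\pi^*=\mathrm{Sp}(\tau,m)$ with $m\ge2$, and
$$
L^S(s,\pi\times\pi^\vee)=\prod_{|j|<m}L^S(s+j,\tau\times\tau^\vee)^{m-|j|}.
$$
The poles are at integers in $[2-m,m]$ and have order at most $m$. Those different from $1$ are cancelled by $\widetilde V_1$. At $s=1$ the factor $j=-1$ vanishes to order at least $2(m-1)\ge m$, by \eqref{zero}. So there is no pole there either.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
Apply Lemma \ref{lem-kernel} to $\II_f$ and use Proposition \ref{prop-mult}. The last assertion of the theorem follows from Lemma \ref{lem-R}(a),(b) and multiplicity one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-cusp}]
In case (a), $\Pi_1(f_1)=0$ for almost all $\Pi_1\notin\cA$. In case (b), the quotient $H(F)\bs H(\A)^1$ is compact, so every $\Pi$ is discrete and Lemma \ref{lem-R} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-trace}]
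Put $(g_\ell,g_r)=(x,\theta(x))$ in Corollary \ref{cor-cusp} and integrate over the compact quotient $H(F)\bs H(\A)^1$. By Lemma \ref{lem-kernel} we may integrate term by term and unfold the geometric side. The number $\tr_{\theta_i}\pi(f_i)$ is a sum of inner products between $\pi$ and $\pi\circ\theta_i$. It therefore vanishes unless these representations are isomorphic.
\end{proof}

\section{Isolating the cusp forms}\label{sec-isolate}

A single cuspidal representation can be isolated by the multipliers of \cite{BLZZ}. To prove Theorem \ref{thm-isolate} we need to isolate all of them, with summable bounds. Proposition \ref{prop-mult} makes this possible.

Choose $V_1$ with $\widetilde V_1(1)=1$. Choose a compact open subgroup $K'$ of the finite adelic points of $G$, equal to $\prod\GL_n(\OO_v)$ outside $S$, under which $f_1$ and $f_2$ are bi-invariant. In this section $\pi$ runs over the members of $\cA$ with $K'$-fixed vectors. We use three known facts.

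First, the minimal $K_\infty$-types of $\pi^\vee$ have highest weight $O(c(\pi))$ \cite[Chapter XV]{Knapp}. Define $\Delta$ on $G$ as in Lemma \ref{lem-kernel}, using the inner product attached to the Cartan involution. Then $\pi^\vee$ contains a $K'$-fixed unit eigenvector $w_\pi$ of $\Delta$ with eigenvalue $O(c(\pi)^2)$.

Second, cuspidal functions of level $K'$ satisfy $\sup|\varphi|\ll\|\Delta^m\varphi\|_2$ for large $m$. Applying Bessel's inequality to the $w_\pi$ and integrating, we get
\begin{equation}\label{count}
\sum_\pi c(\pi)^{-M}<\infty\quad\text{for large }M.
\end{equation}

Third, for some $M$,
\begin{equation}\label{res}
c(\pi)^{-M}\ll r(\pi)\ll c(\pi)^M.
\end{equation}
The upper bound is the convexity bound and the lower bound is \cite[Theorem 3]{Brumley}. Here the finite conductor of $\pi^*$ is bounded in terms of $K'$. The finite local factors in $S$ are bounded above and below at $s=1$, by the bounds towards the Ramanujan conjecture \cite{MS}.

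\begin{prop}\label{prop-isolate}
There are rapidly decreasing $K'$-bi-invariant functions $e_\pi(f_1)$ on $G(\A)^1$ with the following properties. One has $\pi(e_\pi(f_1))=\pi(f_1)$, and $\Pi_1(e_\pi(f_1))=0$ for every other $\Pi_1$ in the spectral decomposition. Each seminorm of $e_\pi(f_1)$ is $O(c(\pi)^{-M})$ for every $M$.
\end{prop}

\begin{proof}
Let $\eta_\pi\in C_c^\infty(A\bs G(F_S))$ be the product of the idempotent of $K'$ and a bump function of mass $1$ and radius $\epsilon/c(\pi)$ at infinity. For $\epsilon$ small and fixed, $\langle\pi^\vee(\eta_\pi)w_\pi,w_\pi\rangle$ is within $\frac12$ of $1$. Rescale $\eta_\pi$ to make it equal to $1$. Each seminorm of $\eta_\pi$ is then bounded by a power of $c(\pi)$.

From a fixed finite set of generators of the center of the enveloping algebra, including $1$, choose $Z_\pi$ whose eigenvalue $\mu_\pi$ on $\pi$ satisfies $|\mu_\pi|\gg c(\pi)$. For $m\ge0$ put
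$$
e_{\pi,m}(g):=\frac1{r(\pi)\mu_\pi^m}\int_{G(\A)^1}\II_{(Z_\pi^m*f_1)\otimes\eta_\pi}(g,x)\,\langle\pi^\vee(x)w_\pi,w_\pi\rangle\,dx.
$$
By Proposition \ref{prop-mult},
$$
\Pi_1(e_{\pi,m})=\frac{\cR(\Pi_1\otimes\pi^\vee)}{r(\pi)\mu_\pi^m}\,\Pi_1(Z_\pi^m*f_1).
$$
So by Lemma \ref{lem-R}, $e_{\pi,m}$ has the required spectral properties for every $m$.

On functions of fixed level and fixed compact support, $f\mapsto\II_f$ is a linear map of Fr\'echet spaces. Each value $\II_f(y)$ is continuous in $f$, by Sobolev's inequality and the unitarity of $\JJ$. By the closed graph theorem the map is continuous. Let $p_1,p_2,\dots$ be seminorms defining rapid decrease on $G(\A)^1$. Using \eqref{res} we obtain
$$
p_j(e_{\pi,m})\le C_{j,m}\,c(\pi)^{M_j-m},
$$
where $C_{j,m}$ is independent of $\pi$ and $M_j$ is independent of $\pi$ and $m$.

Let $m(\pi)$ be the largest $m\le c(\pi)$ such that $C_{j,m}\le c(\pi)$ for $1\le j\le m$. Then $m(\pi)\to\infty$ as $c(\pi)\to\infty$, and $p_j(e_{\pi,m(\pi)})\le c(\pi)^{M_j+1-m(\pi)}$ once $m(\pi)\ge j$. By \eqref{count}, only finitely many $\pi$ have $c(\pi)$ below a given bound. So we may take $e_\pi(f_1)=e_{\pi,m(\pi)}$.
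\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-isolate}]
Put
$$
\II^\cusp:=\sum_\pi r(\pi)\,e_\pi(f_1)\otimes e_{\pi^\vee}(f_2).
$$
By Proposition \ref{prop-isolate}, \eqref{count} and \eqref{res}, the series converges in every seminorm. Hence $\II^\cusp$ is rapidly decreasing, and we may sum it over $H(F)$ term by term. By Lemma \ref{lem-kernel}, the term indexed by $\pi$ gives $r(\pi)K_{\pi(f_1)}(g_{\ell1},g_{r1})K_{\pi^\vee(f_2)}(g_{\ell2},g_{r2})$.
\end{proof}

\end{document}
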